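\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}

\nc{\kk}{{\mathsf{k}}}
\nc{\FF}{{\mathbb{F}}}
\nc{\PP}{{\mathbb{P}}}
\nc{\QQ}{{\mathbb{Q}}}
\nc{\RR}{{\mathbb{R}}}
\nc{\bQQ}{{\overline{\QQ}}}

\nc{\CA}{{\mathcal{A}}}
\nc{\CB}{{\mathcal{B}}}
\nc{\CO}{{\mathcal{O}}}
\nc{\CT}{{\mathcal{T}}}

\nc{\BB}{{\mathbf{B}}}
\nc{\BD}{{\mathbf{D}}}
\nc{\BF}{{\mathbf{F}}}

\nc{\Hom}{\mathop{\mathsf{Hom}}\nolimits}
\nc{\Ext}{\mathop{\mathsf{Ext}}\nolimits}
\nc{\Cone}{\mathop{\mathsf{Cone}}\nolimits}
\nc{\Aut}{\mathop{\mathsf{Aut}}\nolimits}
\nc{\Gal}{\mathop{\mathsf{Gal}}\nolimits}
\nc{\Stab}{\mathop{\mathsf{Stab}}\nolimits}
\nc{\codim}{\mathop{\mathsf{codim}}\nolimits}
\nc{\id}{{\mathsf{id}}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
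\newtheorem{definition}[theorem]{Definition}

\title[A faithful Galois action on exceptional collections]{A faithful Galois action on the braid orbits\\of full exceptional collections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nordskova showed that the braid group need not act transitively on the full exceptional collections
of a smooth projective variety. We construct one blowup of $\PP^4$, defined over $\QQ$, on which
every number field is the field of moduli of a full exceptional collection.
Hence $\Gal(\bQQ/\QQ)$ acts faithfully on the braid orbits, and also on the components of the space of stability conditions.
For a high power of the Hirzebruch surface $\FF_1$ the same holds even modulo autoequivalences.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $\kk$ of characteristic zero
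and let $\BD(X)$ be its bounded derived category. A {\sf full exceptional collection} on $X$ is a sequence
$\BF = (F_1,\dots,F_r)$ of objects generating $\BD(X)$ such that
\begin{itemize}
\item $\Ext^\bullet(F_i,F_i) = \kk$ for all $i$, and
\item $\Ext^\bullet(F_j,F_i) = 0$ for all $j > i$.
\end{itemize}
The braid group acts on such collections by mutations~\cite{Bon}, and one can also shift each term.
We call the classes of the resulting equivalence relation {\sf braid orbits}.
Bondal and Polishchuk conjectured that there is never more than one braid orbit~\cite[Conjecture~2.2]{BP}.

When $X$ is defined over $\QQ$, the group $\Aut(\kk)$ acts on $\BD(X)$ by semilinear equivalences,
so it permutes the full exceptional collections.

\begin{definition}
A number field $K \subset \kk$ is the {\sf field of moduli} of an object $F$ if
\begin{equation*}
\{ g \in \Aut(\kk) \mid gF \cong F \} = \Aut(\kk/K).
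\end{equation*}
For a collection $\BF$ the definition is the same, with $g\BF \cong \BF$ understood termwise.
\end{definition}

The action of $\Aut(\kk)$ commutes with mutations and shifts, so the field of moduli is constant on a braid orbit.
Thus, if one full exceptional collection on $X$ is defined over $\QQ$, the conjecture predicts that no other field occurs.

The conjecture holds for del Pezzo surfaces~\cite{KO}. Chang, Haiden and Schroll disproved its version for abstract
triangulated categories, and observed that a symmetry fixing one collection fixes its whole orbit~\cite[Lemma~5.7]{CHS}.
Nordskova~\cite{Nor} used this observation to find a rational threefold with infinitely many braid orbits.
She also showed that the space $\Stab(X)$ of numerical Bridgeland stability conditions can be disconnected, even modulo autoequivalences.
Field automorphisms were first used as the symmetries in~\cite{Nor} and, independently, by Ouchi and Yoshida~\cite{OY}, who gave further examples.

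The full exceptional collections in~\cite{Nor} and~\cite{OY} are obtained from a standard one by twists in finitely many spherical objects.
So on each of these varieties they form a single class modulo autoequivalences, and all of them are defined over one finite extension of the ground field.
This leaves the question whether the conjecture can be repaired. Does a given variety have only finitely many braid orbits modulo autoequivalences?
If the variety is defined over $\QQ$, are all its full exceptional collections at least defined over one number field?

In this note we show that both answers are negative, and that there is no restriction on the fields at all.
On a suitable blowup of $\PP^4$ in points, lines and planes, \emph{every} number field is the field of moduli of a full exceptional collection
(Theorem~\ref{main}). So $\Gal(\bQQ/\QQ)$ acts faithfully on the braid orbits of this one fourfold, as it does on dessins d'enfants.
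It also acts faithfully on $\pi_0(\Stab(X))$. The same is true for the toric Fano variety $\FF_1^n$ with $n$ large,
where the actions remain faithful modulo autoequivalences. We do not try to make the Picard numbers small,
and we prove nothing about the conjecture for surfaces.

There are two steps. First we write down one quiver with relations whose representations can carry out Horner's rule for an arbitrary polynomial,
and obtain from it exceptional objects with all possible fields of moduli. We do not know whether these objects extend to full collections.
Instead, we show that after tensoring with a quiver of type $A_3$ any exceptional object gives rise to a full exceptional collection from which it can be recovered.
To pass to varieties we use the technique of Kuznetsov~\cite{Kuz} and realize the relevant algebra by a part of a full exceptional collection on a blowup.

\section{Example}

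Denote by $\BB_{n,r}$ the poset of all subsets of $\{1,\dots,n\}$ with at most $r$ elements, the empty one included.
By a representation $M$ of a finite poset $\BB$ we mean a contravariant functor to finite dimensional vector spaces,
so that there is a map $M_\tau \to M_\sigma$ for $\sigma \le \tau$. We write $\BD(\BB)$ for the bounded derived category of representations.
The indecomposable projectives $P_\sigma$ form a full exceptional collection in it, with $\Hom(P_\sigma,P_\tau) = \kk$ for $\sigma \le \tau$ and no other morphisms.

We consider two varieties. For the first, choose $n \ge 5$ points of $\PP^4(\QQ)$, and for $\sigma \in \BB_{n,3}$ let $Z_\sigma$ be the span of the corresponding points.
We assume that any five of the points span $\PP^4$, and that no three planes $Z_\sigma$ with pairwise disjoint index sets have a common point.
Let $X$ be obtained by blowing up the points, then the strict transforms of the lines, and then, one at a time, the strict transforms of the planes.

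After the first step the lines are disjoint. After the second step two planes meet only if their index sets are disjoint, and then they meet transversally in one point.
So each center is a point, a line, or a plane blown up in rational points.
Let $E_\sigma$ be the pullback to $X$ of the exceptional divisor of the blowup with index $\sigma \ne \varnothing$.
The ideal of $Z_\sigma$ generates on $X$ the ideal of the divisor
\begin{equation*}
D_\sigma = \sum_{\varnothing \ne \tau \subset \sigma} E_\tau.
\end{equation*}

The second variety is $X = \FF_1^n$, where $\FF_1$ is the blowup of $\PP^2$ in a rational point.
Here we put $D_\sigma = \sum_{i \in \sigma} e_i$, where $e_i$ is the pullback of the exceptional curve $e$ of the $i$-th factor.
From now on $X$ stands for either of the two varieties.

\begin{lemma}\label{geom}
For $\sigma,\tau \in \BB_{n,3}$ we have
\begin{equation*}
\Ext^\bullet(\CO_X(D_\sigma),\CO_X(D_\tau)) =
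\begin{cases}
\kk, & \text{if $\sigma \subset \tau$},\\
0, & \text{otherwise}.
\end{cases}
\end{equation*}
The line bundles $\CO_X(D_\sigma)$ are a part of a full exceptional collection defined over $\QQ$.
\end{lemma}

\begin{proof}
On $\FF_1$ we have $H^\bullet(\CO(e)) = \kk$ and $H^\bullet(\CO(-e)) = 0$. Moreover, $(\CO,\CO(e),\CO(h),\CO(2h))$,
with $h$ the class of a line, is a full exceptional collection. So for $\FF_1^n$ both claims follow from the K\"unneth formula.

Now let $X$ be the fourfold. The cohomology of $\CO(D_\tau - D_\sigma)$ can be computed on any smooth projective birational model over $\PP^4$
on which the ideals of $Z_\sigma$ and $Z_\tau$ become invertible. Choose coordinates in which both are coordinate subspaces, and take a toric model.
If $H$ is the hyperplane class, then $H - D_\sigma$ is nef. Its polytope $\Delta_\sigma$ is the face of the standard simplex in $\RR^5$
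whose vertices correspond to the coordinates vanishing on $Z_\sigma$.
The cohomology of a difference of two nef toric divisors is expressed through their polytopes by the formula of~\cite{ABKW,AP}:
\begin{equation*}
H^i(\CO((H - D_\sigma) - (H - D_\tau))) = \bigoplus_w \widetilde{H}^{i-1}(\Delta_\tau \setminus (\Delta_\sigma - w),\kk).
\end{equation*}
Here $w$ runs over integer vectors with zero sum of coordinates, and $\widetilde{H}^{-1}(\varnothing,\kk) = \kk$.
If $w \ne 0$, then one coordinate of $w$ is at most $-1$, so $\Delta_\tau \cap (\Delta_\sigma - w)$ is empty or a vertex of $\Delta_\tau$.
Since $\codim Z_\tau \ge 2$, the simplex $\Delta_\tau$ is not a point, and the difference is nonempty and convex.
For $w = 0$ the difference is also convex, and it is empty exactly when $Z_\sigma \subset Z_\tau$, i.e.\ when $\sigma \subset \tau$.
This proves the first claim.

Next we check that $\CO_X(D_\sigma - E_\sigma)$ lies in the subcategory generated by the $\CO_X(D_\tau)$ with $\tau \subsetneq \sigma$.
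For a line bundle $L$ and disjoint effective divisors $A$, $B$ there is an exact sequence
\begin{equation}\label{disj}
0 \to L \to L(A) \oplus L(B) \to L(A+B) \to 0.
\end{equation}
The case $|\sigma| = 1$ is trivial, and~\eqref{disj} gives the case $|\sigma| = 2$. Let $\sigma = \{1,2,3\}$.
By~\eqref{disj} the subcategory contains $L = \CO_X(E_1+E_2+E_3)$. It also contains $L(E_{12}) = \CO_X(D_{12} + E_3)$, and similarly $L(E_{13})$ and $L(E_{23})$.
As the $E_{ij}$ are pairwise disjoint, it contains $L(E_{12}+E_{13}+E_{23})$, as required.

By induction, the $\CO_X(D_\sigma)$ generate the same subcategory as $\CO_X$ together with the sheaves $\CO_{E_\sigma}(D_\sigma)$.
The divisor $D_\sigma - E_\sigma$ is pulled back from the stage preceding the blowup with index~$\sigma$.
Hence $\CO_{E_\sigma}(D_\sigma)$ is the image of a line bundle on the center of that blowup in one of the components of Orlov's decomposition~\cite{Or}.
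On each of our centers any line bundle belongs to a full exceptional collection.
So $\CO_X$ and the $\CO_{E_\sigma}(D_\sigma)$ are a part of a full exceptional collection defined over $\QQ$.
It remains to mutate its other terms to the right.
\end{proof}

We turn to the construction of exceptional objects. Let $V$ be a finite dimensional representation of a quiver with a fixed finite list of relations.
Oriented cycles are allowed, and the relations may involve paths of length zero. Put $v_i = \dim V_i$ and
\begin{equation*}
q(V) = \sum_{\text{vertices } i} v_i^2 \ - \sum_{\text{arrows } i \to j} v_iv_j \ + \sum_{\text{relations } i \to j} v_iv_j.
\end{equation*}
We call $V$ {\sf tight} if its endomorphisms are scalars, all its deformations over $\kk[\epsilon]/\epsilon^2$ are trivial, and $q(V) = 1$.

Our quiver has five vertices. A representation consists of spaces $L,W,W_1,W_2,W_3$ and maps
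\begin{gather*}
x \colon L \to L,\qquad
\beta \colon L \to W,\qquad
T,J \colon W \to W,\qquad
\varphi,\psi \colon W \to L,\\
\iota_s \colon W_s \to W,\qquad
T_s \colon W_s \to W_s \qquad (s = 1,2,3),
\end{gather*}
subject to the relations
\begin{gather}
TJ = JT + J,\qquad T\beta = 0,\qquad T\iota_s = \iota_sT_s \quad (s = 1,2,3),\label{r1}\\
\varphi\beta = 1,\qquad \varphi J\iota_1 = \varphi\iota_1,\qquad \varphi J\iota_2 = \varphi\iota_2,\label{r2}\\
\psi\beta = 1,\qquad \psi J\iota_1 = x\psi\iota_1,\qquad \psi J\iota_2 = \psi\iota_2 + \varphi\iota_2,\qquad \psi\iota_3 = 0.\label{r3}
\end{gather}

Let $K \subset \kk$ be a number field. Choose an algebraic integer $\alpha$ with $K = \QQ(\alpha)$.
Subtracting a large integer from $\alpha$, we may assume that all coefficients of its minimal polynomial $f(t)$ are positive.
Horner's rule gives a sequence of polynomials $1 = f_0,f_1,\dots,f_N = f$ and a partition $\{0,\dots,N-1\} = I_1 \sqcup I_2$ such that
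\begin{equation*}
f_{i+1} = tf_i \quad\text{for $i \in I_1$},\qquad
f_{i+1} = f_i + 1 \quad\text{for $i \in I_2$}.
\end{equation*}
Put $I_3 = \{N\}$. Let $L = \kk$, let $W$ have a basis $w_0,\dots,w_N$, and let $\iota_s$ be the inclusion of the span $W_s$ of the $w_i$ with $i \in I_s$.
Setting $w_{N+1} = 0$, define
\begin{gather*}
x = \alpha,\qquad \beta(1) = w_0,\qquad Tw_i = iw_i,\qquad Jw_i = w_{i+1},\\
T_s = T|_{W_s},\qquad \varphi(w_i) = 1,\qquad \psi(w_i) = f_i(\alpha).
\end{gather*}
All the relations hold, and we get a representation $V(\alpha)$ defined over $K$.
It determines the scalar $x = \alpha$, so its field of moduli is $K$.

\begin{lemma}\label{tight}
The representation $V(\alpha)$ is tight.
\end{lemma}

\begin{proof}
An endomorphism acts on $L$ by a scalar. It acts by the same scalar on $W$, which is spanned by the $J^i\beta(1)$, and hence on the $W_s$.

Consider a deformation over $R = \kk[\epsilon]/\epsilon^2$, and keep the same letters for it. Identify $L$ with $R$.
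The vectors $w_i = J^i\beta(1)$, $0 \le i \le N$, form a basis of $W$. By~\eqref{r1} we have $TJ^i\beta = iJ^i\beta$ for all $i \ge 0$.
Thus $Tw_i = iw_i$, the operator $T - (N+1)$ is invertible, and so $Jw_N = 0$.
The map $\iota_s$ identifies $W_s$ with a $T$-stable direct summand of $W$. The projections onto the lines $Rw_i$ are polynomials in $T$,
so this summand is spanned by some of the $w_i$, necessarily by those with $i \in I_s$.
Now~\eqref{r2} gives $\varphi(w_i) = 1$, and~\eqref{r3} gives $\psi(w_i) = f_i(x)$ and $f(x) = 0$.
Since $\alpha$ is a simple root of $f$, we have $x = \alpha$. So the deformation is trivial.

Finally, put $d = N+1$ and $c = \sum |I_s|^2$. Then
\begin{equation*}
q(V(\alpha)) = (1 + d^2 + c) - (1 + 3d + 3d^2 + c) + (1 + 3d + 2d^2) = 1.\qedhere
\end{equation*}
\end{proof}

Now we turn $V(\alpha)$ into a configuration of subspaces. The devices used are known ones: oriented cycles are removed by copying vertices, as in~\cite{NRS},
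and equations are expressed by incidences, as in the von Staudt constructions behind~\cite{Mn}.
What has to be checked is that they preserve~$q$, because this is what forces $\Ext^2$ to vanish.

\begin{lemma}\label{object}
There is an integer $m$ with the following property. For every number field $K \subset \kk$ the poset $\BB_{m,2}$ has a representation $M$
which is exceptional, is defined over $K$, and has field of moduli $K$.
\end{lemma}

\begin{proof}
We change the quiver twice, in a way independent of $K$. Each time the representation $V = V(\alpha)$ stays tight and defined over $K$, and still determines $\alpha$.

First, adding an arrow together with a relation which expresses it through the old arrows changes neither the representations nor $q$.
Introducing arrows for partial products and partial sums, we may therefore assume that every relation has the form
\begin{equation}\label{normal}
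c = \sum_{r=1}^s b_ra_r,\qquad 0 \le s \le 2,
\end{equation}
where each letter is an arrow or an identity $1_i$.

Second, replace each vertex $i$ by four vertices $i^0,i^1,i^2,i^3$. Replace each letter $a \colon i \to j$, the identities included,
by five arrows $a^{pp'} \colon i^p \to j^{p'}$ with $pp' \in \{01,02,03,13,23\}$.
For $r = 1,2$, each old vertex $i$ and each old arrow $a \colon i \to j$, impose the relations
\begin{equation*}
1_i^{03} = 1_i^{r3}1_i^{0r},\qquad
a^{03} = 1_j^{r3}a^{0r},\qquad
a^{03} = a^{r3}1_i^{0r},
\end{equation*}
and replace~\eqref{normal} by $c^{03} = \sum b_r^{r3}a_r^{0r}$. Extend $V$ by putting $V_i$ at all copies of $i$ and $a$ at all copies of~$a$.
In a deformation the maps $1_i^{01}$, $1_i^{02}$, $1_i^{03}$ are invertible. If we use them to identify the four copies of $V_i$,
the new relations say precisely that the copies of each letter coincide and satisfy~\eqref{normal}. So endomorphisms and deformations are unchanged.
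So is $q$, since an old vertex now contributes $(4-5+2)v_i^2$ and an old arrow contributes $(-5+4)v_iv_j$.

We have reached a quiver without loops whose relations have the form~\eqref{normal}, with arrows $a_r \colon i \to j_r$, $b_r \colon j_r \to l$, $c \colon i \to l$
and pairwise distinct vertices $i,j_1,\dots,j_s,l$.
Put $U = \bigoplus V_i$, and $V_S = \bigoplus_{i \in S} V_i$ for a set $S$ of vertices. For a map $a \colon V_i \to V_S$ with $i \notin S$ let
\begin{equation*}
\Gamma_a = \{ v - av \mid v \in V_i \} \subset U.
\end{equation*}
We make a list of subspaces of $U$ and a list of inclusions between them. Whenever a subspace is listed as a direct sum of earlier ones,
the inclusions of the summands are listed too. Different entries are regarded as different even if the subspaces happen to coincide. We list
\begin{itemize}
\item the subspaces $V_i$;
\item for each arrow $a \colon i \to j$, the sum $V_i \oplus V_j$, the graph $\Gamma_a$, and the inclusion $\Gamma_a \subset V_i \oplus V_j$;
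\item for each relation~\eqref{normal}, with $S = \{j_1,\dots,j_s\}$, the sum $V_{S \cup \{i\}}$, the graph $\Gamma = \Gamma_{(a_1,\dots,a_s)}$, the sums
\begin{equation*}
C_r = \Gamma_{a_r} \oplus \bigoplus_{h \ne i,j_r} V_h,\qquad
C = \Gamma_c \oplus \bigoplus_{r=1}^s \Gamma_{b_r} \oplus \bigoplus_{h \notin S \cup \{i,l\}} V_h,
\end{equation*}
and the inclusions $\Gamma \subset V_{S \cup \{i\}}$, $\Gamma \subset C_r$, $\Gamma \subset C$.
\end{itemize}
Note that $C_r$ and $C$ are the kernels of the maps
\begin{equation*}
u \mapsto u_{j_r} + a_ru_i \in V_{j_r},\qquad
u \mapsto u_l + cu_i + \sum b_ru_{j_r} \in V_l.
\end{equation*}
So the graph of a map $V_i \to V_S$ lies in all the $C_r$ if and only if this map is $(a_1,\dots,a_s)$, and then it lies in $C$ if and only if~\eqref{normal} holds.

Let $A_1,\dots,A_m$ be the listed subspaces. The number $m$ does not depend on $K$, and each pair of entries occurs in at most one listed inclusion.
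Put $M_\varnothing = U$ and $M_{\{p\}} = A_p$. Put $M_{\{p,p'\}} = A_p$ if $A_p \subset A_{p'}$ is listed, and $M_{\{p,p'\}} = 0$ for all other pairs.
With the inclusions as structure maps, this is a representation of $\BB_{m,2}$ defined over $K$.

A morphism $M \to gM$, where $g \in \Aut(\kk)$, is determined by its component on $U$. That component respects the $V_i$ and the $\Gamma_a$, so it is a morphism $V \to gV$.
Hence $\Hom(M,M) = \kk$, and the field of moduli of $M$ is $K$.

A deformation of $M$ over $\kk[\epsilon]/\epsilon^2$ is a free module with a collection of direct summands satisfying the listed inclusions.
By Nakayama's lemma, $U$ is still the direct sum of the $V_i$, each listed sum is still the direct sum of its summands, and each listed graph is still a graph.
By the description of $C_r$ and $C$, the deformation comes from a deformation of $V$, so it is trivial. Thus $\Ext^1(M,M) = 0$.

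The simple representation at $\sigma$ has a Koszul resolution by the $P_\tau$ with $\tau \subset \sigma$. Therefore $\Ext^{>2}(M,M) = 0$ and
\begin{align*}
\chi(M,M) &= \sum_{\tau \subset \sigma} (-1)^{|\sigma \setminus \tau|}\dim M_\sigma \dim M_\tau \\
&= (\dim U)^2 - \sum_p \dim A_p \codim A_p + \sum_{\text{listed } A_p \subset A_{p'}} \dim A_p \codim A_{p'}.
\end{align*}
The space $U$ together with the $V_i$ contributes $\sum v_i^2$. A sum together with the inclusions of its summands contributes $0$.
The graph of a map $V_i \to V_S$ together with its inclusion into $V_{S \cup \{i\}}$ contributes $-v_i\dim V_S$.
The inclusions $\Gamma \subset C_r$ and $\Gamma \subset C$ contribute $v_iv_{j_r}$ and $v_iv_l$.
So in total an arrow $i \to j$ contributes $-v_iv_j$ and a relation contributes $v_iv_l$. We get $\chi(M,M) = q(V) = 1$, whence $\Ext^2(M,M) = 0$.
\end{proof}

The computation of $\Ext$ groups in Lemma~\ref{geom} applies equally to $\BB_{m,2}$ and the blowup of $\PP^3$ in $m$ general rational points and in the lines joining them.
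So every number field is the field of moduli of an exceptional object already on this threefold. One more dimension gives full collections.

\begin{theorem}\label{main}
Let $n \ge m+2$, and let $X$ be the blowup of $\PP^4$ described above or $\FF_1^n$.
For every number field $K \subset \kk$ there is a full exceptional collection on $X$ which is defined over $K$ and has field of moduli~$K$.
\end{theorem}

We first deduce the statements announced in the Introduction.

\begin{corollary}\label{faithful}
If $\kk = \bQQ$, then $\Gal(\bQQ/\QQ)$ acts faithfully on the set of braid orbits of full exceptional collections on $X$, and on $\pi_0(\Stab(X))$.
\end{corollary}

\begin{proof}
Let $g \ne 1$. There is a number field $K$ with $gK \ne K$. Indeed, take a Galois number field $K_0$ on which $g$ acts nontrivially,
and a prime $\mathfrak{p}$ of $K_0$ over an odd prime which splits completely. Then $g\mathfrak{p} \ne \mathfrak{p}$.
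Choose $y \in K_0$ with valuation $1$ at $\mathfrak{p}$ and $0$ at $g\mathfrak{p}$, and put $K = K_0(\sqrt{y})$.
The extension $gK/K_0$ is ramified at $g\mathfrak{p}$, while $K/K_0$ is not.

Let $\BF$ have field of moduli $K$. Then $g\BF$ has field of moduli $gK$, so it lies in another braid orbit.

For stability conditions we argue as in~\cite[Lemma~2.1]{Nor}. The Galois group acts on $\Stab(X)$ by homeomorphisms.
It preserves central charges, since $K_0(X)$ has a basis defined over $\QQ$. The space $\Stab(X)$ is Hausdorff and the central charge map is locally injective~\cite[Theorem~1.2]{Bri}.
So the fixed locus of each element is open and closed, and all points of a connected component have the same stabilizer.

Shift the terms of $\BF$ so that $\Ext^{\le 0}(F_i,F_j) = 0$ for $i \ne j$. Their extension closure is then the heart of a bounded t-structure~\cite[Lemma~3.14]{Mac},
of finite length and with simple objects $F_i$. Setting $Z(F_i) = \sqrt{-1}$ we obtain a stability condition $s_\BF$.
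An element of the Galois group fixes $s_\BF$ if and only if it permutes the $F_i$, and then it fixes each of them, because their classes are distinct.
So the points of the component of $s_\BF$ have stabilizer $\Gal(\bQQ/K)$, and those of the component of $gs_\BF$ have stabilizer $\Gal(\bQQ/gK)$.
\end{proof}

\begin{corollary}
Let $X = \FF_1^n$. Modulo autoequivalences of $\BD(X)$, there are infinitely many braid orbits and infinitely many components of $\Stab(X)$.
If $\kk = \bQQ$, then $\Gal(\bQQ/\QQ)$ acts faithfully on both quotient sets.
\end{corollary}

\begin{proof}
An autoequivalence $\Psi$ takes $s_\BF$ to $s_{\Psi\BF}$. So, by Theorem~\ref{main} and the preceding proof,
it is enough to show that autoequivalences do not change the stabilizer in $\Aut(\kk)$ of an exceptional object $F$.

As $X$ is Fano, its autoequivalences are generated by shifts, twists by line bundles and automorphisms~\cite[Theorem~3.1]{BO}.
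As $X$ is toric, $\Aut(X)$ is generated by the automorphisms of the fan and the identity component $G$~\cite[Corollary~4.7]{Cox}.
Shifts, line bundles and automorphisms of the fan are defined over $\QQ$, so they do not change the stabilizer.

It remains to note that $G$ fixes $F$. Consider the perfect complex on $G$ whose derived fiber at $\gamma$ computes $\Ext^\bullet(F,\gamma^*F)$.
Its fiber at the identity is $\kk$, so nearby it is a line bundle. Hence $\id_F$ extends to a family of morphisms $F \to \gamma^*F$,
and these are isomorphisms for $\gamma$ in a neighborhood of the identity. Such a neighborhood generates $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\CT = \BD(\BB_{m,2})$ and let $M \in \CT$ be the object of Lemma~\ref{object}.
The product $\BB_{m,2} \times \BB_{2,1}$ is a subposet of $\BB_{n,3}$, the second factor using the indices $m+1$ and $m+2$.
By Lemma~\ref{geom}, sending $P_\sigma$ to $\CO_X(D_\sigma)$ defines a fully faithful functor
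\begin{equation*}
\BD(\BB_{m,2} \times \BB_{2,1}) \to \BD(X)
\end{equation*}
over $\QQ$, and the orthogonal to its image is generated by an exceptional collection defined over $\QQ$.
So it suffices to find the required collection in $\BD(\BB_{m,2} \times \BB_{2,1})$.
In this category $\Ext$ groups between exterior products $F \boxtimes u$ are given by the K\"unneth formula.

We start with a way to embed $\CT$. Let $\CT = \langle \CA,\CB \rangle$ be one of the semiorthogonal decompositions
\begin{equation*}
\CT = \langle M^\perp, M \rangle,\qquad \CT = \langle M, {}^\perp M \rangle.
\end{equation*}
Let $u,u' \in \BD(\BB_{2,1})$ be exceptional objects defined over $\QQ$ with $\dim \Ext^\bullet(u,u') = 1$.
We claim that there is an equivalence, defined over $K$,
\begin{equation}\label{reglue}
\Phi \colon \CT \xrightarrow{\ \sim\ } \langle \CA \boxtimes u, \CB \boxtimes u' \rangle.
\end{equation}
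After shifting $u'$ we have a nonzero morphism $\xi \colon u \to u'$. Let $F_\CB \to F$ be the component of $F$ in~$\CB$.
In the first case $F_\CB = \Hom^\bullet(M,F) \otimes M$, and in the second it is the cone of $F \to \Hom^\bullet(F,M)^* \otimes M$, shifted by $[-1]$.
Both formulas are functorial on bounded complexes of projectives. Therefore
\begin{equation*}
\Phi(F) = \Cone\big( F_\CB \boxtimes u \to (F \boxtimes u) \oplus (F_\CB \boxtimes u') \big)
\end{equation*}
is an exact functor defined over $K$. On $\CA$ it is isomorphic to $- \boxtimes u$, and on $\CB$ to $- \boxtimes u'$.
So it is fully faithful on $\CA$ and on $\CB$, and $\Ext^\bullet(\Phi(\CB),\Phi(\CA)) = 0$.
The natural morphism $F \boxtimes u \to \Phi(F)$ is the identity for $F \in \CA$ and is $\pm\id \boxtimes \xi$ for $F \in \CB$.
Hence for $F \in \CA$ and $F' \in \CB$ the functor $\Phi$ acts on morphisms as
\begin{equation*}
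\Ext^\bullet(F,F') \to \Ext^\bullet(F,F') \otimes \Ext^\bullet(u,u'),\qquad \eta \mapsto \pm\eta \otimes \xi,
\end{equation*}
which is bijective. Since $\CA$ and $\CB$ generate $\CT$, the claim follows.

Now $\BB_{2,1}$ is a quiver of type $A_3$. Its six indecomposable representations are all exceptional.
They are the projectives $P_\varnothing,P_1,P_2$, the simples $S_i = P_i/P_\varnothing$, and the injective $I = (P_1 \oplus P_2)/P_\varnothing$.
These presentations give, for $i = 1,2$,
\begin{equation}\label{one}
\begin{gathered}
\Ext^\bullet(P_\varnothing,I) = \Ext^\bullet(P_i,I) = \kk,\\
\Ext^\bullet(S_2,P_1) = \Ext^\bullet(S_1,P_2) = \kk[-1],
\end{gathered}
\end{equation}
and
\begin{equation}\label{zero}
\begin{gathered}
\Ext^\bullet(P_i,P_\varnothing) = \Ext^\bullet(S_i,I) = 0,\\
\Ext^\bullet(S_1,S_2) = \Ext^\bullet(S_1,P_1) = \Ext^\bullet(P_2,P_1) = 0.
\end{gathered}
\end{equation}
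Consider the subcategories
\begin{align*}
\CT_0 &= \langle M^\perp \boxtimes P_\varnothing,\ M \boxtimes I \rangle,\\
\CT_1 &= \langle M \boxtimes S_2,\ {}^\perp M \boxtimes P_1 \rangle,\\
\CT_2 &= \langle M \boxtimes S_1,\ {}^\perp M \boxtimes P_2 \rangle.
\end{align*}
There are no morphisms from $M$ to $M^\perp$ or from ${}^\perp M$ to $M$.
Together with the first line of~\eqref{zero} this gives $\Ext^\bullet(\CT_i,\CT_0) = 0$ for $i = 1,2$.
Together with the second line it gives $\Ext^\bullet(\CT_2,\CT_1) = 0$.

The objects $I,S_1,S_2$ generate $\BD(\BB_{2,1})$. So the subcategory generated by $\CT_0,\CT_1,\CT_2$ contains $M \boxtimes u$ for every $u$.
It then contains $\CT \boxtimes P_\varnothing$, $\CT \boxtimes P_1$ and $\CT \boxtimes P_2$. Thus
\begin{equation*}
\BD(\BB_{m,2} \times \BB_{2,1}) = \langle \CT_0,\CT_1,\CT_2 \rangle.
\end{equation*}
By~\eqref{reglue} and~\eqref{one}, each $\CT_i$ is the image of $\CT$ under a fully faithful functor defined over $K$.
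Applying these three functors to the collection of indecomposable projectives in $\CT$, we obtain a full exceptional collection $\BF$ defined over $K$.

Finally, suppose that $g \in \Aut(\kk)$ fixes $\BF$. Then it preserves $\CT_0$, so $gM \boxtimes I \in \CT_0$.
For every $F \in {}^\perp M$ we have $F \boxtimes P_1 \in \CT_1$, and therefore, by~\eqref{one},
\begin{equation*}
\Ext^\bullet(F,gM) = \Ext^\bullet(F \boxtimes P_1, gM \boxtimes I) = 0.
\end{equation*}
This means that $gM$ lies in the subcategory generated by $M$. Both are exceptional representations, so $gM \cong M$, and $g \in \Aut(\kk/K)$ by Lemma~\ref{object}.
Hence $K$ is the field of moduli of $\BF$.
\end{proof}

\end{document}
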